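# On rationally integrable planar Minkowski and symplectic billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** A planar Minkowski billiard is defined by two curves: the boundary $K$ of the table and the curve $T$ of unit momenta. When $T$ is a circle, a billiard with an additional integral polynomial in the momentum is bounded by a conic. This is Bolotin's Conjecture, proved by Bialy, Mironov and Glutsyuk. We solve the same problem for an arbitrary smooth norm, without assuming either curve to be algebraic or analytic. We classify all pairs of $C^\infty$-smooth arcs with non-vanishing curvature whose billiard has a rational first integral. Either both arcs are conics, or they are orbits of two dual one-parameter affine groups and there is an integral linear in the momentum. The second class contains algebraic curves of every degree and transcendental curves. We deduce that a Minkowski billiard defined by two ovals is polynomially integrable if and only if both are ellipses, and that a rationally integrable symplectic billiard is bounded by a conic.

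## 1. Introduction

### 1.1. The problem, the results in brief and plan of the paper

The billiard flow in an ellipse has a quadratic first integral independent of the energy. Bolotin [10] conjectured that no other smooth closed curve gives a billiard with an additional integral polynomial in the velocity. This algebraic version of the Birkhoff Conjecture was proved by Bialy, Mironov and Glutsyuk [8, 11]. Its analogue for outer billiards was posed by Tabachnikov [21] and proved by Glutsyuk and Shustin [15].

For two other standard models, Minkowski billiards [16] and symplectic billiards [3], the question has, to our knowledge, remained open. The earlier proofs rely on a fixed quadratic form or on a family of projective involutions, and a general norm provides neither.

Throughout the paper $V$ is a real plane, $V^*$ is its dual, and $\langle q,p\rangle$ is the pairing. An *oval* is a closed convex $C^\infty$-smooth curve with non-vanishing curvature.

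**Definition 1.1** [16]. Let $T\subset V^*$ be an oval surrounding the origin. It defines a norm $\|v\|=\max_{p\in T}\langle v,p\rangle$, which need not be symmetric. Let $n(p)\in V$ be an outer normal to $T$ at $p$. Let $U\subset V$ be a domain bounded by a curve $K$.

In the *Minkowski billiard* a state $(x,p)\in U\times T$ moves with constant $p$, while $x$ moves in the direction $n(p)$. When $x$ reaches $q\in K$, the momentum $p$ is replaced by the second point $p'\in T$ such that $p'-p$ annihilates the tangent line to $K$ at $q$.

**Definition 1.2.** The billiard is *polynomially integrable* if there is a finite sum $F(x,p)=\sum_\alpha f_\alpha(x)p^\alpha$, with $f_\alpha$ continuous on $\overline U$, that is constant along trajectories and non-constant on $U\times T$.

We show that for two ovals this happens only when both are ellipses. The result comes from a local classification, which has a new feature: integrable arcs need not be conics.

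The results are stated in Subsections 1.2 and 1.3, and the proofs are outlined in Subsection 1.4. Section 2 treats algebraic curves, Section 3 treats arbitrary smooth arcs, and Section 4 contains the applications.

### 1.2. Main result: classification of rationally integrable billiard pairs

**Definition 1.3.** A *billiard pair* consists of two regular $C^\infty$-smooth arcs $K=\{q(s)\}\subset V$ and $T=\{p(t)\}\subset V^*$ with non-vanishing curvature. They are parametrized by the same open interval $I$ so that $\langle \dot q(s),\dot p(t)\rangle=0$ exactly on the diagonal $D=\{s=t\}$.

The function $s\mapsto\langle q(s),\dot p(t)\rangle$ has a non-degenerate critical point at $s=t$, and the same holds with the roles of the arcs exchanged. Hence there are two non-trivial smooth involutions near $D$:
$$\sigma_1(s,t)=(s',t),\quad q(s')-q(s)\parallel \dot q(t);\qquad \sigma_2(s,t)=(s,t'),\quad p(t')-p(t)\parallel\dot p(s).$$
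They describe the free flight and the reflection, and $\beta=\sigma_2\circ\sigma_1$ is the billiard map. One has
$$s'=2t-s+O((s-t)^2),\qquad t'=2s-t+O((s-t)^2).\tag{1.1}$$

**Remark 1.4.** By (1.1), the map $\beta$ fixes $D$ pointwise and has a non-trivial unipotent differential there, so all its iterates are distinct. Also, a smooth function invariant under $\sigma_1$ and $\sigma_2$ has zero differential along $D$, and hence is constant on $D$.

**Definition 1.5.** A billiard pair is *rationally integrable* if there is a real rational function $F$ on $V\times V^*$, called an *integral*, with the following properties. In a neighborhood of $D$ the function $F(q(s),p(t))$ is defined on a dense subset, is non-constant on every open subset, and is invariant under $\sigma_1$ and $\sigma_2$.

**Example 1.6.** A pair is *conical* if $K$ and $T$ lie in conics $\{Q_K=0\}$ and $\{Q_T=0\}$. Set
$$J(q,p)=\langle\nabla Q_T(p),\nabla Q_K(q)\rangle .$$
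For $q,q'\in K$ one has $\langle q'-q,\nabla Q_K(q)+\nabla Q_K(q')\rangle=0$, and similarly for $T$. So both involutions change the sign of $J$, and $J^2$ is an integral. For a circle $T$ this is the Joachimsthal integral.

**Example 1.7.** A pair is *homogeneous* if there is a non-constant function
$$N(q,p)=\langle Aq+a,\,p\rangle+\langle q,\,a^*\rangle,\qquad A\in\operatorname{End}V,\ a\in V,\ a^*\in V^*,$$
such that the vector field $\nabla_pN=Aq+a$ is tangent to $K$ and the vector field $\nabla_qN=A^*p+a^*$ is tangent to $T$. Then $A\ne0$, since the arcs are curved. The function $N$ is constant along the chords defining $\sigma_1$ and $\sigma_2$, so it is an integral, of Noether type. For instance, for every real $r\neq0,1$ one can take
$$K\subset\{q_2=q_1^r\},\qquad T\subset\{p_2=-p_1^r\},\qquad N=q_1p_1+rq_2p_2 .$$
Logarithmic spirals and graphs of exponentials give further examples.

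**Theorem 1.8.** *A billiard pair is rationally integrable if and only if it is conical or homogeneous.*

Thus a rationally integrable pair always has a polynomial integral of degree at most two in $p$. This contrasts with projective billiards, where the minimal degree of a rational integral is unbounded [12].

### 1.3. Applications: the algebraic Birkhoff Conjecture for Minkowski and symplectic billiards

**Theorem 1.9.** *The Minkowski billiard defined by ovals $K$ and $T$ is polynomially integrable if and only if both $K$ and $T$ are ellipses.*

**Theorem 1.10.** *Let $T$ be a real-analytic oval that is not an ellipse. Then no connected table whose boundary has a $C^\infty$-smooth reflecting arc of non-zero curvature is polynomially integrable.*

In Theorem 1.10 the table need not be convex or bounded, and the rest of its boundary is arbitrary.

In the *symplectic billiard* on a curve $\gamma$, three points $x,y,z\in\gamma$ are consecutive if $z-x$ is parallel to the tangent line at $y$. We call it *rationally integrable* if there is a rational function $\Phi$ on $V\times V$ with the following properties near the diagonal of $\gamma\times\gamma$. It is defined on a dense subset, is non-constant on every open subset, and satisfies $\Phi(x,y)=\Phi(y,z)$ for consecutive points, in either direction of travel.

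**Theorem 1.11.** *The symplectic billiard on a connected $C^\infty$-smooth curve with non-vanishing curvature is rationally integrable if and only if the curve lies in a conic.*

### 1.4. Plan of the proofs

Our starting point is the method of Glutsyuk's paper on dual multibilliards [13]. There, reflections with a common rational integral act on the parameter line of an invariant pencil of conics. Since level sets are algebraic, this action is finite, and a composition of reflections with infinite orbits cannot preserve a finite intersection with a level curve.

Here the complexified reflections are multivalued and no pencil is given in advance. We let them act on the curve that parametrizes the irreducible components of the level curves.

**Step 1** (Subsection 2.1). Let $K$ and $T$ be algebraic. We show that each reflection acts on the parameter curve with full symmetric monodromy, and that the two actions coincide. In particular, $K$ and $T$ have the same degree $d$.

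**Step 2** (Subsection 2.2). A generic component is the closure of a one-dimensional algebraic group. The $d$ points where a trajectory line meets $K$ differ by translations of infinite order.

**Step 3** (Subsections 2.3 and 2.4). For $d\ge3$, the finite set of points lying over a singularity of $K$ must be compatible with these translations. This forces the pair to be homogeneous.

**Step 4** (Section 3). We show that a rationally integrable pair containing a transcendental arc is homogeneous. An equation for the affine curvature then joins the local conclusions.

### 1.5. Historical remarks

Minkowski billiards were introduced by Gutkin and Tabachnikov [16]. They are related to symplectic capacities and Mahler's conjecture [5]. Questions on their integrability appear in the problem list [1]; see also the survey [9].

Symplectic billiards are due to Albers and Tabachnikov [3], and their relation to Minkowski billiards is studied in [2]. Baracco and Bernardi [6] proved that a symplectic billiard whose whole phase space is foliated by invariant curves is an ellipse. Baracco, Bernardi and Nardi [7] treated centrally symmetric tables foliated up to a curve of 4-periodic orbits. The recent preprints [19] address the near-boundary Birkhoff Conjecture for closed Euclidean tables. These results concern closed curves, and none of them implies Theorems 1.8–1.11. Conversely, we say nothing about integrals that are merely smooth or analytic.

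Rationally integrable projective billiards were classified in [12, 13]. For a circle $T$, Theorem 1.8 gives a new proof of the $C^\infty$-smooth planar case of [8, 11].

We borrow two further ideas. Dividing the invariant area form by the differential of the integral is classical; it is applied to dual billiards on conics in [14]. Lemma 2.4 is a form of an argument of Hrushovski and Itai [17] on generalized Jacobians. In the language of [18], it produces a core for a correspondence of curves.

## 2. Algebraic billiard pairs

In this section we prove the following special case of Theorem 1.8.

**Theorem 2.1.** *A rationally integrable pair of algebraic arcs is conical or homogeneous over some subinterval of $I$.*

After shrinking $I$, we may take the parametrizations analytic and assume that the arcs lie in irreducible complex projective curves. We denote these curves again by $K$ and $T$, their degrees by $d_1,d_2\geq2$, and their normalizations by $\widetilde K,\widetilde T$.

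### 2.1. Action of the reflections on the parameter curve

Let $L=\mathbb C(\widetilde K\times\widetilde T)$. We regard $L$ as a subfield of the field of meromorphic germs at a generic point $o\in D$. The involutions $\sigma_1,\sigma_2$ act on these germs. In dual linear coordinates set
$$y_1=q_1+q_2\frac{dp_2}{dp_1},\qquad y_2=p_1+p_2\frac{dq_2}{dq_1},$$
$$L_1=\mathbb C(\widetilde T)(y_1),\qquad L_2=\mathbb C(\widetilde K)(y_2).$$

Thus $L_1$ is the function field of the surface $Y_1$ of pairs $(p,\ell)$, where $p\in T$ and $\ell\subset V$ is a line of direction $n(p)$. The fiber of $\widetilde K\times\widetilde T\dashrightarrow Y_1$ over a generic $(p,\ell)$ is $K\cap\ell$. The surface $Y_2$ is defined symmetrically. One has $[L:L_i]=d_i$, and $\sigma_i$ fixes $L_i$. The non-zero 2-form
$$\Omega=dq_1\wedge dp_1+dq_2\wedge dp_2=dy_1\wedge dp_1=dq_1\wedge dy_2\tag{2.1}$$
is a pullback both from $Y_1$ and from $Y_2$.

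**Lemma 2.2.** *The Galois closure of $L/L_i$ has group $S_{d_i}$. Consequently $L/L_i$ has no proper intermediate fields, and $L_i=\{f\in L: f\circ\sigma_i=f\}$.*

**Proof.** Take $i=1$. The intersection of $K$ with the generic line $q_1+uq_2=y$ has Galois group $S_{d_1}$ over $\mathbb C(u,y)$, by the uniform position lemma [4, Chapter III, §1].

Its Galois group over $\overline{\mathbb C(u)}(y)$ is a normal subgroup. That subgroup contains a transposition, because a generic pencil of parallel lines contains a line that is simply tangent to $K$ at one point and transversal to it elsewhere. So it is all of $S_{d_1}$. The field $L_1$ lies between these two fields, which gives the first statement.

The functions fixed by $\sigma_1$ form an intermediate field different from $L$, which gives the last statement. $\square$

Let $F$ be the integral. Set $M_0=L_1\cap L_2$, so that $F\in M_0$. Let $M$ be the algebraic closure of $\mathbb C(F)$ in $L$. The curve $B$ with function field $M$ parametrizes the irreducible components of the level curves of $F$.

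**Lemma 2.3.** *One has $M_0\subset M$, and $b\circ\sigma_1=b\circ\sigma_2$ for every $b\in M$. Hence $M\cap L_1=M\cap L_2=M_0$.*

**Proof.** If $M_0\not\subset M$, then $L$ is finite over $M_0$. But the iterates of $\beta$ give infinitely many distinct embeddings of $L$ over $M_0$ into the field of germs. This is impossible.

Since $o$ is generic, $F$ or $1/F$ is holomorphic at $o$. By Remark 1.4 it is constant on $D$. After a Möbius change of $F$ we can write $F=w^l$, where $w$ is a local coordinate with $D=\{w=0\}$.

Each $\sigma_i$ multiplies $w$ by a root of unity, and by (1.1) this root is $-1$. Every $b\in M$ satisfies $db\wedge dw=0$, so it is a function of $w$. Therefore $b\circ\sigma_1=b\circ\sigma_2$. The last statement now follows from Lemma 2.2. $\square$

**Lemma 2.4.** *Let $\pi_i:C\to C_i$, $i=1,2$, be finite morphisms of irreducible smooth projective curves over an algebraically closed field $k$ of characteristic zero. Let $\omega_i$ be non-zero rational 1-forms on $C_i$ with the same pullback $\omega$. Then $k(C_1)\cap k(C_2)\neq k$.*

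**Proof.** By Rosenlicht's theory of generalized Jacobians [20, Chapter V], there are a connected commutative algebraic group $G$, an invariant 1-form $\eta$ on $G$ and a rational map $f:C\dashrightarrow G$ with $f^*\eta=\omega$.

If $\eta$ vanishes on two connected algebraic subgroups, it vanishes on their sum. Taking the quotient by the largest such subgroup, we may assume that there is no non-trivial one.

Then every rational map $g:C\dashrightarrow G$ with $g^*\eta=0$ is constant. Indeed, for a large number of summands, the map $(x_j,y_j)_j\mapsto\sum_j(g(x_j)-g(y_j))$ is dominant onto a connected algebraic subgroup. It pulls $\eta$ back to zero, so this subgroup is trivial.

Let $e_i=\deg\pi_i$, and define $f_i:C_i\dashrightarrow G$ by summing $f$ over the fibers of $\pi_i$. Then $f_i^*\eta=e_i\omega_i$, so the map $e_if-f_i\circ\pi_i$ is constant. Hence $e_1e_2f$ factors through both $C_1$ and $C_2$. It is non-constant, since it pulls $\eta$ back to $e_1e_2\omega$. $\square$

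Let $k$ be an algebraic closure of $M_0$. By Lemma 2.3, the field $M_0$ is algebraically closed in $L_i$. So $L_i\otimes_{M_0}k$ is the function field of an irreducible smooth projective curve $C_i$ over $k$. By (2.1), the equation
$$\Omega=\omega_i\wedge dF\tag{2.2}$$
defines a non-zero rational 1-form $\omega_i$ on $C_i$.

**Proposition 2.5.** *One has $L=L_1\otimes_{M_0}M=L_2\otimes_{M_0}M$. In particular $d_1=d_2=[M:M_0]=:d$, and the Galois closure of $M/M_0$ has group $S_d$.*

**Proof.** Suppose $M=M_0$. Then $L\otimes_{M_0}k$ is the function field of an irreducible curve covering $C_1$ and $C_2$, and $\omega_1,\omega_2$ have the same pullback to it. But
$$k(C_1)\cap k(C_2)=(L_1\cap L_2)\otimes_{M_0}k=k,$$
which contradicts Lemma 2.4.

So $M\neq M_0$, and $M\not\subset L_i$ by Lemma 2.3. Lemma 2.2 gives $L=L_iM$. Since $M_0$ is algebraically closed in $L_i$, the field $L_i$ is linearly disjoint over $M_0$ from every algebraic extension of $M_0$. All the statements follow. $\square$

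If $d=2$, the pair is conical. **For the rest of Section 2 we assume $d\ge3$.**

### 2.2. Dynamics on a generic level curve

By Proposition 2.5, each of the $d$ embeddings $M\to k$ over $M_0$ identifies $k(C_1)$ with $k(C_2)$. We obtain isomorphisms
$$\varphi_1,\dots,\varphi_d:C_1\to C_2,\qquad \varphi_j^*\omega_2=\omega_1 .$$
The group $\operatorname{Gal}(k/M_0)$ permutes them through the full group $S_d$.

The inclusions $\mathbb C(\widetilde K)\subset L_2$ and $\mathbb C(\widetilde T)\subset L_1$ define morphisms $q:C_2\to\widetilde K$ and $p:C_1\to\widetilde T$ over $k$. They are non-constant, since a non-constant function of $s$ alone, or of $t$ alone, does not lie in $M_0$.

A generic point $z\in C_1$ determines a line $\ell(z)$, whose intersection points with $K$ are the points $q(\varphi_jz)$. The map $\ell$ extends to a morphism from $C_1$ to the dual projective plane. By continuity, for **every** $z\in C_1$,
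$$\sum_{j=1}^d[q(\varphi_jz)]\ \text{ is the divisor cut on }\widetilde K\text{ by }\ell(z).\tag{2.3}$$
The same holds for $T$ and the points $p(\varphi_j^{-1}z)$, $z\in C_2$.

**Proposition 2.6.** *Identify $C_1$ and $C_2$ with one curve $C$ by means of $\varphi_1$, and write $\omega=\omega_1$. Then $C$ is the smooth completion of a group $E$, which is an elliptic curve, $\mathbb G_m$ or $\mathbb G_a$. The form $\omega$ is translation invariant. Each $\varphi_j$ is the translation by some $\theta_j\in E$, and $\theta_i-\theta_j$ has infinite order for $i\ne j$.*

**Proof.** Let $B_0$ be the curve with function field $M_0$. The surface $\widetilde K\times\widetilde T$ is birational to both $Y_1\times_{B_0}B$ and $Y_2\times_{B_0}B$. The passage from the first presentation to the second is $(z,b)\mapsto(\varphi_bz,b)$, where $\varphi_b$ is the isomorphism of fibers corresponding to $b\in B$.

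In the $i$-th presentation $\sigma_i$ changes only the coordinate $b$. By Lemma 2.3, both involutions change it to the same point $\bar b$, and $\bar b\neq b$ because $M\not\subset L_1$. Therefore
$$\beta(z,b)=(\varphi_b^{-1}\varphi_{\bar b}\,z,\ b).$$
Since $\beta$ has infinite order, so does one of the automorphisms $\varphi_i^{-1}\varphi_j$. As $S_d$ is doubly transitive, all of those with $i\ne j$ do.

So $C$ has an automorphism of infinite order preserving $\omega$, and its genus is at most one. The zeros and poles of $\omega$ are periodic points of this automorphism.

- In genus one there are no periodic points, so $\omega$ is holomorphic.
- In genus zero the automorphism is $z\mapsto z+c$, or $z\mapsto cz$ with $c$ not a root of unity. Then $\omega$ is proportional to $dz$ or to $dz/z$, respectively.

In each case the automorphisms preserving $\omega$ are exactly the translations. $\square$

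### 2.3. Singular points. Monomial form of the level curves

**Proposition 2.7.** *One has $E=\mathbb G_m$, and $\widetilde K,\widetilde T$ are rational. They have coordinates $S$ and $R$, defined over $\mathbb C$, such that*
$$S\circ q=c_1z^m,\qquad R\circ p=c_2z^n,\qquad c_1,c_2\in k^*,\quad m,n\in\mathbb N .$$

**Proof.** We treat $K$. The proof for $T$ is the same, with $\theta_j$ replaced by $-\theta_j$.

**Claim 1.** *No point of $E$ is mapped to a singular point of the projective curve $K$.*

Let $Z\subset E$ be the finite set of points mapped to a given singular point, and suppose $Z\neq\emptyset$. Take $w\in Z$ and any index $i$. The line $\ell(w-\theta_i)$ passes through the singular point, so it meets $K$ there with multiplicity at least two. By (2.3), there is $j\ne i$ with $w-\theta_i+\theta_j\in Z$.

The differences $\theta_i-\theta_j$ are non-zero in $E(k)\otimes\mathbb Q$. Hence there is a homomorphism of abstract groups $\chi:E(k)\to\mathbb R$ for which the numbers $\chi(\theta_j)$ are distinct. Choose $w\in Z$ minimizing $\chi$, and choose $i$ maximizing $\chi(\theta_i)$. Then $\chi(w-\theta_i+\theta_j)<\chi(w)$, a contradiction. The claim is proved.

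Suppose that $E=C$ is elliptic. By Claim 1, the curve $K$ is smooth. Its genus is at most one and $d\geq3$, so it is a smooth cubic. The map $q$ is then an isogeny followed by a translation, and so $\sum_jq(z+\theta_j)$ is non-constant in the group law of the cubic. This contradicts (2.3), since collinear triples have constant sum. Thus $C$ and $\widetilde K$ are rational.

**Claim 2.** *Let $z_0\in C\setminus E$. Let $S$ be a coordinate on $\widetilde K$ vanishing at $q(z_0)$, and write $S(z)$ for $S(q(z))$. Then lines meet the branch $q(z_0)$ with multiplicities $0<r<d$ for some $r$, and the non-zero numbers*
$$\rho_j=\lim_{z\to z_0}\frac{S(z+\theta_j)}{S(z)}$$
*satisfy $\prod_j(x-\rho_j)=x^d+\alpha x^r+\gamma$ for some $\alpha,\gamma\in k$.*

The limits are taken with respect to the valuation of $k(C)$ at $z_0$. The line sections of $\widetilde K$ are given by a three-dimensional space of polynomials in $S$ of degree at most $d$. Choose a basis $\Pi_0,\Pi_1,\Pi_2$ of it with vanishing orders $0=r_0<r_1<r_2$ at $S=0$. Put $\varepsilon=S(z)$. By (2.3),
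$$\prod_j\Big(x-\frac{S(z+\theta_j)}{\varepsilon}\Big)=\sum_{i=0}^2 h_i(z)\,\frac{\Pi_i(\varepsilon x)}{\varepsilon^{r_i}},\qquad h_i\in k(C).$$
As $z\to z_0$, the three polynomials on the right tend to non-zero multiples of the linearly independent monomials $x^{r_i}$. So the $h_i$ have finite limits, and $\prod_j(x-\rho_j)$ is a combination of these monomials. It has degree $d$, so $r_2=d$. The claim is proved.

If $E=\mathbb G_a$, then all $\rho_j$ equal $1$. This is impossible, because $(x-1)^d$ has $d+1\ge4$ terms.

So $E=\mathbb G_m$, and we now write it multiplicatively. Let $m,m'$ be the ramification indices of $q$ at $0$ and $\infty$. Let $r,r'$ be the corresponding numbers from Claim 2. At $0$ one has $\rho_j=\theta_j^m$, and at $\infty$ one has $\rho_j=\theta_j^{-m'}$. Passing to reciprocal roots at $\infty$, we get
$$\prod_j(x-\theta_j^m)=x^d+\alpha x^r+\gamma,\qquad \prod_j(x-\theta_j^{m'})=x^d+\alpha'x^{d-r'}+\gamma'.\tag{2.4}$$
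No ratio of two roots with different indices is a root of unity. Therefore $\alpha,\alpha'\neq0$ and $\gcd(r,d)=1$.

**Claim 3.** *One has $r+r'=d$ and $m=m'$.*

We first show that $\theta_1/\theta_2\notin\mathbb C$. An element $g\in\operatorname{Gal}(k/M_0)$ preserves $\omega$, so it conjugates the translation by $\theta$ to the translation by $g(\theta)^{\pm1}$. If $\theta_1/\theta_2=c\in\mathbb C$, double transitivity gives $\theta_i/\theta_j=c^{\pm1}$ for all $i\ne j$. The identity $(\theta_1/\theta_2)(\theta_2/\theta_3)=\theta_1/\theta_3$ then shows that an odd power of $c$ equals $1$. This contradicts Proposition 2.6.

Hence there is a valuation $v$ of $k$, trivial on $\mathbb C$, with $v(\theta_1/\theta_2)\neq0$. The Newton polygon of the first trinomial in (2.4) therefore has two edges. It has $r$ roots of valuation $v(\gamma/\alpha)/r$, and $h:=d-r$ roots of the smaller valuation $v(\alpha)/h$, which we call *large*.

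Applying the same reasoning to the second trinomial gives $d-r'=r$. Let $\Delta>0$ be the difference between the two values taken by $v(\theta_j)$. Exchanging $0$ and $\infty$ if necessary, we may assume $h\ge2$.

A large root $\rho$ of the first trinomial satisfies
$$\rho^h=-\alpha\Big(1+\frac{\gamma}{\alpha\rho^r}\Big),\qquad v\Big(\frac\gamma{\alpha\rho^r}\Big)=rm\Delta>0.\tag{2.5}$$
After rescaling $x$ by an $h$-th root of $-\alpha$, the trinomial reduces to $x^r(x^h-1)$ in the residue field. So the ratio of two distinct large roots $\theta_i^m,\theta_j^m$ reduces to an $h$-th root of unity $\zeta\ne1$. Moreover $\zeta^r\neq1$, since $\gcd(r,h)=1$.

Set $c=(\theta_i/\theta_j)^h$. Dividing the equations (2.5) for these two roots gives
$$v(c^m-1)=rm\Delta .$$
The second trinomial gives $v(c^{m'}-1)=rm'\Delta$ in the same way. If $v(x-1)>0$, then $v(x^l-1)=v(x-1)$ for every $l\in\mathbb N$. So both valuations equal $v(c^{mm'}-1)$, and $m=m'$. The claim is proved.

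Since $\gcd(r,d)=1$ and $d\ge3$, we have $r\ne r'$. Hence $q(0)\neq q(\infty)$. One of $r,r'$ is at least two, so the corresponding branch is singular. By Claim 1, it has a single preimage in $C$. Thus $\deg q=m$, and $q$ is totally ramified at both $0$ and $\infty$.

Each of the branches $q(0)$ and $q(\infty)$ has contact of order $d\geq3$ with a line. The curve $K$ has only finitely many such branches, so they are defined over $\mathbb C$. A coordinate $S$ with its zero at $q(0)$ and its pole at $q(\infty)$ has the required form. $\square$

### 2.4. The Noether integral. Proof of Theorem 2.1

We have $L=\mathbb C(S,R)\subset L\otimes_Mk=k(C)$. By Proposition 2.7, the $k$-derivation $z\partial_z$ restricts to $L$ as the vector field
$$W=mS\,\partial_S+nR\,\partial_R .$$
One has $W(F)=0$. Since $\omega$ is a constant multiple of $dz/z$, one also has $\omega(W)\in k\cap L=M$. By (2.2), the form $i_W\Omega=\omega(W)\,dF$ is closed, so $W$ preserves $\Omega$.

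In the local coordinates $\xi=\frac1m\log S$ and $\eta=\frac1n\log R$ we have $W=\partial_\xi+\partial_\eta$ and $\Omega=\langle q_\xi,p_\eta\rangle\,d\xi\wedge d\eta$. Therefore
$$\langle q_{\xi\xi}(\xi),p_\eta(\eta)\rangle+\langle q_\xi(\xi),p_{\eta\eta}(\eta)\rangle=0\quad\text{for all }\xi,\eta .$$
Evaluating this at two values of $\eta$ with independent vectors $p_\eta$ gives $q_{\xi\xi}=Aq_\xi$ for a constant matrix $A$. Substituting back gives $p_{\eta\eta}=-A^*p_\eta$. Hence
$$q_\xi=Aq+a,\qquad -p_\eta=A^*p+a^*$$
for constant vectors $a,a^*$.

This yields a function $N$ as in Example 1.7, with complex coefficients. Along the real arcs the tangency conditions are real linear equations in $(A,a,a^*)$. So the real or the imaginary part of $N$ shows that the pair is homogeneous. Theorem 2.1 is proved. $\square$

## 3. Smooth billiard pairs. Proof of Theorem 1.8

An arc is *transcendental* if none of its subarcs lies in an algebraic curve. A *Nash function* is a real-analytic algebraic function. If a Nash function on a connected planar domain vanishes on a transcendental arc, it vanishes identically: the constant term of its minimal polynomial vanishes on the arc.

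### 3.1. Chord involutions of a transcendental arc

**Lemma 3.1.** *Let $F=P/Q$ be an integral of a billiard pair, and let $K$ be transcendental. Then $F(\cdot,p(t))$ is constant along the lines of direction $\dot q(t)$. More precisely, for every $t$ the polynomial*
$$H_t(x,\lambda)=P(x+\lambda\dot q(t),p(t))\,Q(x,p(t))-P(x,p(t))\,Q(x+\lambda\dot q(t),p(t))$$
*vanishes identically.*

**Proof.** Suppose the contrary. Shrink $I$ so that $H_t\not\equiv0$ for all $t\in I$, and so that on $I\times I$ the involution $\sigma_1$ is defined, preserves $F$ and has $\partial s'/\partial t\neq0$. Write $q(s')=q(s)+\lambda(s,t)\dot q(t)$. Then $H_t(q(s),\lambda(s,t))=0$.

*Step 1: the arc $K$ is a leaf of a Nash direction field.*

Since $K$ is transcendental, the derivatives $\partial_\lambda^jH_t$ cannot all vanish identically at the points $(q(s),\lambda(s,t))$. Take the first one that does not, and apply the implicit function theorem to the preceding one. On some open set of pairs $(s,t)$ we get $q(s')=\iota_t(q(s))$, where
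$$\iota_t(x)=x+\Lambda(x,t)\,\dot q(t).$$
Here $\Lambda$ is smooth, and both $\Lambda$ and $\partial_t\Lambda$ are Nash in $x$. The same argument with $t$ fixed gives a Nash map $\iota_t$ of this form near some subarc of any prescribed subarc of $K$.

The Jacobian of $\iota_t$ is not identically zero. Otherwise its image, which contains a subarc of $K$, would lie in an algebraic curve. Passing to a smaller subarc, we may take $\iota_t$ to be a local diffeomorphism.

For fixed $t$, the Nash vector field $(d\iota_t)^{-1}\partial_t\iota_t$ is non-zero and tangent to $K$, because $\partial_t\iota_t(q(s))=\dot q(s')\,\partial s'/\partial t$. Shrinking $I$, we may assume that $K$ is a leaf of a Nash direction field
$$dx_2/dx_1=\mu(x)$$
whose leaves have non-zero curvature.

Fix $x^0\in K$. For $x$ near $x^0$ and $u$ near $\mu(x^0)$, let
$$j_u(x)=x+\lambda_u(x)\,(1,u)$$
be the second intersection point of the leaf through $x$ with the line of slope $u$ through $x$. This map is analytic in $(u,x)$.

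*Step 2: each map $j_u$ is Nash.*

Let $q(t)$ be the point of $K$ with tangent slope $u$. Let $c$ be a local analytic first integral of the direction field, with $dc\ne0$ and $c|_K=0$. By the Morse lemma with a parameter, and up to the sign of $c$, there are analytic coordinates $(\xi,\eta)$ centered at $q(t)$ such that $\eta$ is constant on the lines of slope $u$ and $c=\eta-\xi^2$. In them $j_u(\xi,\eta)=(-\xi,\eta)$.

Take a Nash local diffeomorphism $\iota_t$ as in Step 1, near a point of $K$ close to $q(t)$. It preserves the direction field along $K$, and hence everywhere, since $K$ is transcendental. So $c\circ\iota_t=g\circ c$ for an analytic germ $g$ with $g(0)=0$. The map $\iota_t$ also preserves $\eta$. Thus $\xi'=\xi\circ\iota_t$ satisfies
$$\xi'^2=\xi^2+c-g(c).\tag{3.1}$$

If $g$ is the identity, then $\iota_t=j_u$ on an open set, and $j_u$ is Nash.

Otherwise, consider (3.1) over a complex polydisc $\{|\xi|<\delta,\ |c|<\varepsilon\}$, with $\varepsilon$ small, that contains the chosen point of $K$. The right-hand side has simple zeros there, so (3.1) defines an irreducible double cover. Its two sheets are the graphs of $\iota_t$ and $j_u\circ\iota_t$. The polynomial relations satisfied on the first sheet hold on the whole cover. Hence $j_u\circ\iota_t$ is Nash, and so is $j_u$.

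*Step 3: the dependence on $u$ is algebraic.*

The derivative of $\mu$ along the tangent line to $K$ at $x^0$ is non-zero. So there is a Nash path $o(u)$ on this line with $\mu(o(u))=u$.

We claim that the Taylor coefficients of $\lambda_u$ at $o(u)$ are Nash functions of $u$. Normalize a first integral $c_u$ by $c_u(o(u)+(0,y))=y$. The equation $\partial_1c_u+\mu\,\partial_2c_u=0$ expresses its Taylor coefficients at $o(u)$ as polynomials in those of $\mu$. The function $\lambda_u$ is the solution of
$$\lambda^{-1}\big(c_u(x+\lambda(1,u))-c_u(x)\big)=0,$$
and the $\lambda$-derivative of the left-hand side at $(o(u),0)$ is non-zero. The claim follows.

By Step 2, there is $l$ such that, for uncountably many $u$, the monomials $x_1^{i_1}x_2^{i_2}\lambda_u(x)^{i_3}$ of degree at most $l$ are linearly dependent. Form the matrix of their Taylor coefficients at $o(u)$. Its maximal minors are Nash functions of $u$ with uncountably many zeros, so they vanish identically. Therefore these monomials are linearly dependent over the field of algebraic functions of $u$.

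Thus $\lambda_u(x)$ is Nash in $(u,x)$. But then $u\mapsto j_u(x^0)$ is a non-constant Nash path lying in $K$. This contradicts the transcendence of $K$. $\square$

### 3.2. Transcendental pairs are homogeneous

**Proposition 3.2.** *If one of the arcs of a rationally integrable pair is transcendental, then the pair is homogeneous.*

**Proof.** By symmetry, let $K$ be transcendental. We first show that $T$ is transcendental too.

Suppose that $T$ is algebraic over some subinterval. By Lemma 3.1, the function $F$ descends to a non-constant rational function $\Psi$ on the algebraic surface $Y_1$ of pairs $(p,\ell)$. The diagonal $D$ is mapped to the arc formed by the pairs $(p(t),\ell_t)$, where $\ell_t$ is the tangent line to $K$ at $q(t)$.

This arc has no algebraic subarc, since the dual of an algebraic curve is algebraic. So $\Psi$ is regular on some subarc of it. By Remark 1.4, $\Psi$ is constant on that subarc, which is therefore algebraic. This is a contradiction.

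Now Lemma 3.1 applies to both arcs. For $p\in T$, the gradient $\nabla_qF(x,p)$ is tangent to $T$ at $p$, for every $x$ where it is defined. It is not identically zero, since a $\sigma_2$-invariant function of $t$ alone is constant. The identity
$$\det\big(\nabla_qF(x,p),\nabla_qF(\tilde x,p)\big)=0$$
holds for $p\in T$, and hence for all $p$. So the direction of $\nabla_qF$ is a rational direction field $\tau(p)$ that depends only on $p$ and is tangent to $T$. Likewise, the direction of $\nabla_pF$ is a rational direction field $\tau'(q)$ tangent to $K$. Neither field is constant, since the arcs are curved.

Choose a point $(q^0,p^0)$ at which $F$ is regular, both gradients are non-zero, and $\tau$ has non-zero derivative along the kernel of $\tau'(q^0)$. Let $\mathcal H$ be the germ of the level hypersurface of $F$ at this point. For fixed $p$, its slice lies in a line $\ell(p)\subset V$ annihilated by $\tau(p)$. For fixed $q$, its slice $\{p:q\in\ell(p)\}$ lies in a line annihilated by $\tau'(q)$.

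When $p$ moves from $p^0$ along the slice of $q^0$, the line $\ell(p)$ turns about $q^0$ with non-zero speed. When $p$ moves transversally to this slice, the line leaves $q^0$ with non-zero speed. So $p\mapsto\ell(p)$ is an analytic local diffeomorphism to the plane of lines.

Its inverse sends the pencil of lines through each $q$ near $q^0$ into a line. Thus the inverse sends an open set of lines to lines, and by analyticity it sends all lines to lines. By the local fundamental theorem of projective geometry, it is projective.

Therefore $\mathcal H$ is given by an equation $N(q,p)=\text{const}$, with $N$ affine in each variable. On $\mathcal H$ the gradients of $N$ and $F$ are proportional. Hence $\nabla_qN$ is parallel to $\tau(p)$, and $\nabla_pN$ is parallel to $\tau'(q)$, on open sets and so everywhere. The pair is homogeneous. $\square$

### 3.3. Affine curvature. End of the proof of Theorem 1.8

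Let $\kappa$ denote the equi-affine curvature of an arc, as a function of the equi-affine length $\varsigma$. Conics are exactly the curves with constant $\kappa$.

**Lemma 3.3.** *Let a connected $C^\infty$-smooth curve have non-vanishing curvature. Suppose that every subarc contains a smaller one that lies in a conic or is tangent to a non-zero affine vector field. Then the curve is analytic. If it is closed, it is an ellipse.*

**Proof.** The flow of a field $Aq+a$ for time $\vartheta$ multiplies $d\varsigma$ by $e^{\vartheta\operatorname{tr}A/3}$ and $\kappa$ by $e^{-2\vartheta\operatorname{tr}A/3}$. So along a curved orbit either $\kappa$ is constant, or $\kappa=c(\varsigma-\varsigma_0)^{-2}$. In both cases
$$2\kappa\kappa''=3\kappa'^2 .\tag{3.2}$$
Thus (3.2) holds on a dense set, and by continuity everywhere.

Where $\kappa\ne0$, equation (3.2) says that $|\kappa|^{-1/2}$ is an affine function of $\varsigma$. An affine function stays bounded on a finite interval, so $\kappa$ vanishes either everywhere or nowhere. In both cases $\kappa$ is analytic, and so is the curve. On a closed curve $\kappa$ is periodic, hence constant, and the curve is an ellipse. $\square$

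**Proof of Theorem 1.8.** Sufficiency was shown in Examples 1.6 and 1.7.

Let a pair be rationally integrable, and take any subinterval of $I$. Either one of the arcs is transcendental over a smaller interval, or both are algebraic over a smaller interval. By Proposition 3.2 or Theorem 2.1, the pair is conical or homogeneous over a still smaller interval.

By Lemma 3.3, both arcs are analytic. So the equations of the conics, or the tangency conditions of Example 1.7, extend from one subinterval to the whole arcs. $\square$

## 4. Minkowski and symplectic billiards. Proofs of Theorems 1.9, 1.10 and 1.11

### 4.1. Polynomial integrals of the flow. Proofs of Theorems 1.9 and 1.10

The next lemma is well known for the Euclidean norm; see [10].

**Lemma 4.1.** *Let $U$ be a connected domain, let $T$ be an oval, and let $F$ be as in Definition 1.2. Then $F$ coincides on $\overline U\times T$ with a polynomial in $(x,p)$.*

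**Proof.** The functions $F(x,\cdot)|_T$ lie in a finite-dimensional space of restricted polynomials. So there are points $p^1,\dots,p^l\in T$ and polynomials $e_j$ such that
$$F(x,p)=\sum_{j=1}^l e_j(p)\,F(x,p^j),\qquad p\in T .\tag{4.1}$$
The function $F(\cdot,p^j)$ is annihilated by the directional derivative $\partial_{n(p^j)}$, in the sense of distributions. Hence $\prod_j\partial_{n(p^j)}$ annihilates every function $F(\cdot,p)$.

On a disc in $U$, the function $F(\cdot,p)$ depends only on a linear form vanishing on $n(p)$. If $n(p)$ is parallel to none of the $n(p^j)$, it is therefore a polynomial of degree less than $l$. By continuity, the same holds for the finitely many remaining $p$. Since $U$ is connected, each $F(\cdot,p)$ is a single polynomial. Now apply (4.1). $\square$

Thus $F(\cdot,p)$ is a polynomial in a linear form vanishing on $n(p)$. We will use the following consequence:

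$(*)$ *If $F(\cdot,p)$ is constant on a curved arc, then it is constant on $V$.*

**Proof of Theorem 1.9.** Let $K=\{Q_K=0\}$ and $T=\{Q_T=0\}$ be ellipses. Consider the discriminant of the quadratic polynomial
$$\lambda\mapsto Q_K\big(x+\lambda\nabla Q_T(p)\big).$$
It is quadratic in $p$ and constant along the free motion. For $x\in K$ it equals $J^2$, so it is invariant under reflections. It is the required integral.

Conversely, let $F$ be an integral. It is a polynomial by Lemma 4.1. We check that it is non-constant on every open subset of $K\times T$.

Suppose $F=c$ on a product of arcs $K_0\times T_0$. By $(*)$, we have $F(\cdot,p)\equiv c$ for $p\in T_0$. Take any $p'\in T$. The chords joining $p'$ to the points of $T_0$ fill an interval of directions. Hence, for all $q$ in some arc of $K$, the reflection at $q$ exchanges $p'$ with a point of $T_0$. On that arc $F(q,p')=c$, so $F(\cdot,p')\equiv c$ by $(*)$. Thus $F$ is constant, a contradiction.

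Every point of $K$, and every point of $T$, belongs to a billiard pair formed by short arcs of $K$ and $T$. The function $F$ is an integral of each such pair. By Theorem 1.8 and Lemma 3.3, both ovals are ellipses. $\square$

**Proof of Theorem 1.10.** Suppose that $F$ is an integral. It is a polynomial by Lemma 4.1. Form a billiard pair from a curved boundary arc and an arc of $T$. The function $F$ is invariant under both involutions of this pair.

If $F=c$ on an open subset of the product of these arcs, then by $(*)$ we have $F(\cdot,p)\equiv c$ for $p$ in an arc of $T$. By analyticity this holds for all $p\in T$, which is excluded. So the pair is rationally integrable.

By Theorem 1.8, equation (3.2) holds on an arc of $T$, and by analyticity it holds on all of $T$. As in the proof of Lemma 3.3, the oval $T$ is an ellipse. This is a contradiction. $\square$

### 4.2. Symplectic billiards. Proof of Theorem 1.11

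It suffices to treat a short arc $\gamma$. Identify $V^*$ with $V$ so that $\langle x,y\rangle=\det(x,y)$. Then $(\gamma,\gamma)$ is a billiard pair; compare [2]. For consecutive points $x,y,z$ one has $\sigma_1(x,y)=(z,y)$. The involution $\sigma_2$ is conjugate to $\sigma_1$ by the exchange of $x$ and $y$.

If $\gamma$ is conical, the function $J^2$ is symmetric and $\sigma_1$-invariant. So it is an integral of the symplectic billiard.

Conversely, let $\Phi$ be an integral, and set $\widetilde\Phi(x,y)=\Phi(y,x)$. Both $(x,y,z)$ and $(z,y,x)$ are consecutive triples, so $\sigma_1$ exchanges $\Phi$ and $\widetilde\Phi$. Hence each function
$$F_\varepsilon=(\Phi-\varepsilon)(\widetilde\Phi-\varepsilon),\qquad\varepsilon\in\mathbb R,$$
is invariant under $\sigma_1$ and $\sigma_2$.

Two of these functions cannot be constant on the same open set, since then $\Phi+\widetilde\Phi$ and $\Phi\widetilde\Phi$ would be constant there, and $\Phi$ would be constant on a smaller open set. So the open sets on which the different $F_\varepsilon$ are locally constant are pairwise disjoint. Only countably many of them are non-empty. Thus some $F_\varepsilon$ is an integral of the pair $(\gamma,\gamma)$.

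By Theorem 1.8, it remains to consider the case when this pair is homogeneous, with integral $N$. By Remark 1.4, the polynomial $N(x,x)$, of degree at most two, is constant on $\gamma$. If this polynomial is non-constant, then $\gamma$ lies in a conic.

Otherwise $N(x,x)\equiv0$, and so
$$N(x,y)=c\det(x-x^0,\,y-x^0)$$
for some point $x^0$ and some $c\ne0$. The tangency condition then says that $\gamma$ is tangent to the radial vector field centered at $x^0$. So $\gamma$ is a straight segment, which is excluded. Theorem 1.11 is proved. $\square$
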